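\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{corollaryB}{Corollary B}
\newtheorem*{theoremC}{Theorem C}
\newtheorem*{exa-nono}{Example}
\newtheorem*{rem-nono}{Remark}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\eps}{\varepsilon}

\title{Zeta functions of geodesic currents from line arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
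We prove that the Ruelle zeta function of every filling geodesic current on a closed surface of genus at least two extends holomorphically to the half-plane $\Re s>0$. This covers the marked length spectrum of any Riemannian or reversible Finsler metric, with no condition on curvature or conjugate points. The proof rests on a local formula for the inverse of the exponential distance kernel of a geodesic arrangement, for which we establish a determinant identity and uniform Fredholm estimates. We also show that the continuation depends continuously on the current, continue the associated Poincar\'e series, and bound the entropy of a current from below in terms of its self-intersection.
\end{abstract}

\section{Introduction}

This paper concerns the analytic continuation of zeta functions formed from the lengths of curves on a closed oriented surface $S$ of genus at least two. We show that continuation to a fixed half-plane requires neither regularity nor uniform hyperbolicity. It suffices that the lengths are computed by intersection with a positive measure.

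The natural setting is that of Bonahon's \emph{geodesic currents} \cite{Bo86,Bo88}. Write $S=\Gamma\backslash\mathbb H^2$ for an auxiliary hyperbolic metric. A current is a $\Gamma$-invariant Radon measure on the space of unoriented geodesics of $\mathbb H^2$. Closed curves define currents, and their geometric intersection number extends to a bilinear form $i$. A current $\mu$ is \emph{filling} if $i(\mu,\mu')>0$ for every current $\mu'\neq0$. The length functions $\ell_\mu:=i(\mu,-)$ of filling currents include those of negatively curved metrics \cite{Ot}, of flat metrics from quadratic differentials \cite{DLR}, of simple generating sets \cite{Er}, and of Hitchin and maximal representations \cite{MZ}. We consider the Euler product
\[
\zeta_\mu(s):=\prod_{\gamma}\bigl(1-e^{-s\ell_\mu(\gamma)}\bigr)
\]
over the primitive conjugacy classes of $\Gamma$. Its abscissa of absolute convergence is the \emph{entropy} $h(\mu)\in(0,\infty)$. The problem is whether, and how far, $\zeta_\mu$ continues past the line $\Re s=h(\mu)$.

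\begin{theoremA}
For every filling geodesic current $\mu$ on $S$, the function $\zeta_\mu$ extends holomorphically to $\Re s>0$. If filling currents $\mu_j$ converge to $\mu$, then $\zeta_{\mu_j}\to\zeta_\mu$ locally uniformly on this half-plane.
\end{theoremA}

The proof is completed in Section~\ref{sec:limit}, where we also treat Poincar\'e series. To state the consequence for metrics, let $\ell_g(\gamma)$ denote the length of a shortest closed curve in the free homotopy class $\gamma$.

\begin{corollaryB}
Let $g$ be any smooth Riemannian or reversible Finsler metric on $S$. Then the product $\prod_\gamma(1-e^{-s\ell_g(\gamma)})$ over primitive conjugacy classes extends holomorphically to $\Re s>0$. The extension depends continuously on $g$ in the $C^0$ topology.
\end{corollaryB}

\begin{exa-nono}
For a hyperbolic metric the product equals $Z_{\mathrm{Sel}}(s)/Z_{\mathrm{Sel}}(s+1)$, where $Z_{\mathrm{Sel}}$ is Selberg's zeta function \cite{Se}. Its zeros in $\Re s>0$ are the points at which $s(1-s)$ is an eigenvalue of the Laplacian. By Theorem A and Hurwitz's theorem, each of these zeros persists under small perturbations in the space of all currents.
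\end{exa-nono}

Earlier continuation theorems use a hyperbolic flow and some regularity. For smooth Anosov flows, meromorphic continuation to the plane is due to Giulietti--Liverani--Pollicott \cite{GLP}, with a microlocal proof by Dyatlov--Zworski \cite{DZ}, following Ruelle's work in the analytic category \cite{Ru}. Pollicott--Sharp \cite{PS} treat Hitchin representations, and Dang--Rivi\`ere \cite{DR} treat Poincar\'e series of negatively curved surfaces. For H\"older suspension flows, Pollicott \cite{Po} obtains a strip whose width depends on the H\"older exponent, and gives examples with essential singularities. For surfaces without conjugate points, Climenhaga--Knieper--War \cite{CKW} determine the leading asymptotics of the counting function. We know of no published continuation past the entropy for a general current or a general Riemannian metric. A current need not satisfy any H\"older estimate, and in our argument positivity takes the place of regularity.

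The proof of Theorem A has three steps.
\begin{enumerate}
\item We approximate $\mu$ by long closed geodesics $c$ with small weights (Lemma~\ref{lem:fine}). The zeta function of $c$ is, up to explicit factors, the determinant of a matrix $M_c$ indexed by the components of $S\setminus c$.
\item The matrix $M_c$ is a difference operator (Proposition~\ref{prop:form}). Its size tends to infinity, but it is coercive on a subspace of bounded codimension (Proposition~\ref{prop:fredholm}).
\item The logarithmic derivative of the zeta function is controlled by the norm of $M_c^{-1}$ (Proposition~\ref{prop:logder}). The approximating zeta functions therefore form a normal family.
\end{enumerate}
The first step is an exact identity, which we state separately.

\begin{theoremC}
Let $c$ be a filling primitive closed geodesic for a negatively curved metric on $S$, whose only multiple points are $V$ double points. Let $M_c(q)$ be the matrix of Definition~\ref{def:M}. Then, for small $|q|$,
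\[
\prod_\gamma\bigl(1-q^{i(c,\gamma)}\bigr)=\frac{(1-q^2)^{2V}}{(1-q^{2V})^2}\,\det M_c(q).
\]
The right-hand side is rational in $q$ and holomorphic for $|q|<1$.
\end{theoremC}

\begin{rem-nono}
Theorem C is a two-dimensional relative of the Ihara--Bass formula for graphs \cite{Ih,Ba}. The kernel that we invert is Varchenko's matrix \cite{Va}, here for an infinite arrangement. The inversion is an inclusion--exclusion of Brianchon--Gram type, of a kind also familiar from Leinster's theory of magnitude \cite{Le}. The compactness in the second step is a discrete form of velocity averaging \cite{GLPS}.
\end{rem-nono}

\noindent\textbf{Conventions.} Conjugacy classes are nontrivial, and $\gamma$ and $\gamma^{-1}$ are counted separately. Currents carry the weak-$*$ topology. A primitive closed geodesic with $V$ double points and no other multiple points has $i(c,c)=2V$. The letter $C$ denotes positive constants that may change from line to line.

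\section{Currents and arrangements}

\subsection{Approximation by closed geodesics}

We use the following results of Bonahon \cite{Bo86,Bo88}. The space of currents is metrizable, and the multiples of closed geodesics are dense in it. The form $i$ is continuous. Hyperbolic length extends to a continuous homogeneous function $\ell_0$, positive on nonzero currents, and the set $\{\ell_0=1\}$ is compact.

It follows that $\mu$ is filling if and only if $\ell_\mu\ge\ell_0/C$ on conjugacy classes for some $C$, and that $\{\mu':i(\mu,\mu')\le1\}$ is then compact. It also follows that
\begin{equation}\label{eq:ratio}
\mu_n\to\mu\text{ with $\mu$ filling}\quad\Longrightarrow\quad \ell_{\mu_n}/\ell_\mu\to1\text{ uniformly on conjugacy classes.}
\end{equation}
In this situation $h(\mu_n)\to h(\mu)$, and $\zeta_{\mu_n}\to\zeta_\mu$ on $\Re s>h(\mu)$.

\begin{definition}
A \emph{fine approximation} of $\mu$ is a sequence $\mu_n=w_nc_n\to\mu$, where the $c_n$ are primitive closed geodesics and the weights $w_n>0$ tend to zero.
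\end{definition}

\begin{lemma}\label{lem:fine}
Every filling current has a fine approximation.
\end{lemma}
\begin{proof}
Choose $w_nc_n\to\mu$ with $c_n$ primitive. If $w_n\not\to0$, then a subsequence of the $c_n$ has bounded length, so $\mu$ is a multiple of a closed geodesic. The currents that are not such multiples are dense, so a diagonal argument covers the remaining case.
\end{proof}

\begin{construction}[Arrangements]\label{con:arr}
Fix a fine approximation of a filling current $\mu$. We first remove the points of multiplicity greater than two from $c_n$. Move a strand slightly off such a point, keeping it geodesic except along two short arcs that meet no other strand. Then make it geodesic again by a conformal change of metric supported near these arcs. This only requires prescribing the normal derivative of the conformal factor, so the change can be made arbitrarily $C^2$-small.

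We may thus assume that $c_n$ has only double points and is geodesic for a metric that has curvature in $[-2,-\frac12]$ and is $2$-bi-Lipschitz to the hyperbolic metric. We may also assume that $c_n$ has moved by less than $1/n$. From now on we use this metric, write $\rho$ for its distance function on the universal cover $\widetilde S$, and drop the index $n$ from $c$ and $w$.

The lifts of $c$ are called \emph{lines}. They cut $\widetilde S$ into relatively open \emph{cells}, namely regions, edges and vertices. The set $\st\sigma$ of regions whose closure contains the cell $\sigma$ has $2^{\codim\sigma}$ elements. For points or cells $x,y$, let $\delta(x,y)$ be the number of lines that strictly separate them, and put $d:=w\delta$. Let $V$ be the number of vertices modulo $\Gamma$.
\end{construction}

\begin{lemma}\label{lem:geom}
The following hold for large $n$, with constants independent of $n$.
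\begin{enumerate}
\item A ball of radius $r$ meets at most $C_r/w$ lines.
\item $\rho/C-C\le d\le C\rho+C$.
\item The regions are convex polygons of diameter at most $C$. The length of $c$ is at most $C/w$, and $1/C\le w^2V\le C$.
\end{enumerate}
\end{lemma}
\begin{proof}
The measures $\mu_n$ are uniformly bounded on compact sets of geodesics. Together with cocompactness, this gives (1). Covering a segment by unit balls gives the upper bound in (2).

For the lower bound, fix $o\in\widetilde S$. We use the standard fact that there is a finite set $F\subset\Gamma$ such that each $\gamma\in\Gamma$ admits $f\in F$ with $\ell_0(\gamma f)\ge\operatorname{dist}_{\mathbb H^2}(o,\gamma o)-C$. (One chooses $f$ so that the directions of $\gamma fo$ and $f^{-1}\gamma^{-1}o$, seen from $o$, are a definite angle apart.) After moving $o$ slightly off the lines, we have $d(o,\gamma fo)\ge\ell_{\mu_n}(\gamma f)\ge\ell_0(\gamma f)/C$ by \eqref{eq:ratio}. By (1), moving either point a bounded distance changes $d$ by a bounded amount. This proves (2).

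The claim on regions follows from (2). The remaining claims follow from $w\ell_0(c)\to\ell_0(\mu)$ and $2w^2V\to i(\mu,\mu)>0$.
\end{proof}

The same proof applies to a single geodesic $c$ as in Theorem C, with $w=1$ and with constants depending on $c$ and the metric. The rest of this section applies to both settings. Note that $\Gamma$ acts freely on cells, since they are bounded and $\Gamma$ is torsion-free.

\subsection{The distance kernel and its inverse}

\begin{definition}\label{def:M}
Let $|q|<1$. The \emph{distance kernel} is the matrix $K(R,R'):=q^{\delta(R,R')}$, indexed by regions. Its restriction to $\st\sigma$ is $k^{\otimes\codim\sigma}$, where $k=\left(\begin{smallmatrix}1&q\\q&1\end{smallmatrix}\right)$ is indexed by the two sides of a line. Let $N_\sigma$ be the matrix $(k^{-1}-1)^{\otimes\codim\sigma}$ on $\st\sigma$, extended by zero. For a convex open set $U\subset\widetilde S$ put
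\[
M_U:=\sum_{\sigma\cap U\neq\emptyset}N_\sigma .
\]
This matrix is indexed by the regions that meet $U$, and $K_U$ denotes the restriction of $K$ to these regions. We write $M:=M_{\widetilde S}$. The finite matrix $M_c=M_c(q)$ is the restriction of $M$ to $\Gamma$-invariant functions on regions.
\end{definition}

The matrix $M_c(q)$ is symmetric and rational in $q$. It is holomorphic for $|q|<1$, and $M_c(0)=1$.

\begin{proposition}\label{prop:inverse}
We have $M_UK_U=1$.
\end{proposition}
\begin{proof}
Fix a region $Q$ that meets $U$. Let $\sigma^-$ and $\sigma^+$ be the regions of $\st\sigma$ nearest to and farthest from $Q$ with respect to $\delta$. On $\st\sigma$ we have $K(-,Q)=q^{\delta(\sigma^-,Q)}K(-,\sigma^-)$. The matrix $(k^{-1}-1)k=1-k$ exchanges the two sides of a line and multiplies by $-q$. Hence $N_\sigma K(-,Q)$ is supported at $\sigma^+$, with value $(-1)^{\codim\sigma}q^{\delta(\sigma^+,Q)}$.

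Call an edge of a region $R$ a \emph{front edge} if its line separates $R$ from $Q$. Let $E\subset\partial R$ consist of the front edges and the vertices between two front edges. We obtain
\[
(M_UK_U)(R,Q)=q^{\delta(R,Q)}\bigl(1-\#\{\text{edges of $E$ meeting }U\}+\#\{\text{vertices of $E$ in }U\}\bigr).
\]
For $R=Q$ this is $1$. For $R\neq Q$, choose $p\in Q\cap U$. By convexity, $E\cap U$ is exactly the set of points at which the rays from $p$ that meet $R\cap U$ enter $R$. The directions of these rays form a nonempty open interval. Thus $E\cap U$ is a single open arc, and the bracket vanishes.
\end{proof}

We next express $M$ through difference quotients. Orient $c$, and label the two lines at each vertex $v$ by $1$ and $2$, equivariantly under $\Gamma$. Let $\epsilon_j\colon\st v\to\{\pm1\}$ be $+1$ on the left of line $j$. For $I\subset\{1,2\}$ put $\epsilon_I=\prod_{j\in I}\epsilon_j$. For a function $\varphi$ on regions, define $D_I\varphi(v)$ by
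\[
\varphi|_{\st v}=\sum_Iw^{|I|}D_I\varphi(v)\,\epsilon_I,\qquad\text{and put}\quad|\nabla\varphi|^2:=\sum_I|D_I\varphi|^2 .
\]
The sum includes the mean value $D_\emptyset\varphi$. For $w\le1$ we have $|\nabla(\varphi\psi)|\le C|\nabla\varphi||\nabla\psi|$. Moreover,
\begin{equation}\label{eq:leibniz}
D_{12}(\varphi\psi)=D_\emptyset\varphi\,D_{12}\psi+D_{12}\varphi\,D_\emptyset\psi+D_1\varphi\,D_2\psi+D_2\varphi\,D_1\psi .
\end{equation}
Put $\tau:=(1-q)/(1+q)$ and $t:=\tau/w$. Let $\nu$ be the curvature form of the metric divided by $2\pi$.

\begin{proposition}\label{prop:form}
There are $\Gamma$-invariant numbers $\theta_v\in[-1,1]$, independent of $q$, such that the bilinear form of $M$ is
\begin{equation}\label{eq:form}
\begin{split}
M(\varphi,\psi)=\int\varphi\psi\,d\nu+w^2\sum_v\Bigl(&t^2D_\emptyset\varphi\,D_\emptyset\psi+D_1\varphi\,D_1\psi+D_2\varphi\,D_2\psi\\
&+t^{-2}D_{12}\varphi\,D_{12}\psi+\theta_vD_{12}(\varphi\psi)\Bigr)
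\end{split}
\end{equation}
whenever the sums over cells converge absolutely. The same formula describes $M_c$, with the integral and the sum taken modulo $\Gamma$.
\end{proposition}
\begin{proof}
Write a function on the two sides of a line as $x_0\pm x_1$. As bilinear forms, $k^{-1}-1=T-\frac12$, where $T(x,y)=\tau x_0y_0+\tau^{-1}x_1y_1$. Expand $N_v=(T-\frac12)^{\otimes2}$. The terms linear in $T$ give $-\frac12T_e$ for each of the four edges $e$ at $v$. Since an edge has two ends, they cancel the terms $T_e$ of the $N_e$. A region $R$ with $n_R$ sides receives the diagonal term $1-n_R/2+n_R/4$. Therefore
\[
M(\varphi,\psi)=\sum_R\Bigl(1-\frac{n_R}4\Bigr)\varphi(R)\psi(R)+\sum_v(T\otimes T)(\varphi,\psi).
\]
The second sum gives the first four terms in the bracket of \eqref{eq:form}. By Gauss--Bonnet,
\[
1-\frac{n_R}{4}=\nu(R)+\frac1{2\pi}\sum_{\text{corners of }R}\Bigl(\frac\pi2-\text{angle}\Bigr).
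\]
The four values of $\frac\pi2-\text{angle}$ at a vertex $v$ have the form $\frac\pi2\theta_v\epsilon_{12}$ with $|\theta_v|\le1$. Collecting the corner terms by vertices gives $w^2\theta_vD_{12}(\varphi\psi)(v)$.
\end{proof}

\subsection{Euler products from determinants}

Fix a primitive element $\gamma\in\Gamma$ with axis $\alpha$, and put $L=i(c,\gamma)\ge1$. Let $m_\gamma=2$ if $\alpha$ is a line, and $m_\gamma=1$ otherwise. The open $r$-neighborhood $U_r$ of $\alpha$ is convex and meets finitely many regions modulo $\gamma$. Write $M_r$ and $K_r$ for the associated matrices. For a $\gamma$-invariant matrix $B$ and $|z|=1$, define
\[
B[z](R,R'):=\sum_{j\in\mathbb Z}z^jB(R,\gamma^jR'),
\]
where $R$ and $R'$ range over orbit representatives. By Proposition~\ref{prop:inverse}, the finite matrices $M_r[z]$ and $K_r[z]$ are inverse to each other.

\begin{lemma}\label{lem:annulus}
Up to a factor independent of $z$, the determinant of $M_r[z]$ is $\bigl((1-zq^L)(1-z^{-1}q^L)\bigr)^{m_\gamma}$.
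\end{lemma}
\begin{proof}
The distances of cells from $\alpha$ form a discrete set. Let $r>0$, let $\eps$ be small, and let $X$ be the set of regions at distance exactly $r$ from $\alpha$. Jacobi's identity for complementary minors gives
\begin{equation}\label{eq:jacobi}
\det K_r[z]=\det K_{r+\eps}[z]\cdot\det\bigl(M_{r+\eps}[z]|_X\bigr).
\end{equation}
Since $\partial U_r$ is strictly convex, the closure of a region in $X$ touches $\overline{U_r}$ at a single point. If two such regions share a cell that meets $U_{r+\eps}$, then they touch it at the same point. So $M_{r+\eps}|_X$ is a direct sum of finite blocks, which $\gamma$ permutes freely. The last factor in \eqref{eq:jacobi} is therefore independent of $z$. It remains to treat small $r$.

Suppose first that $\alpha$ is not a line. A region that meets $U_r$ either meets $\alpha$ or touches it at a single point. The argument just given removes the regions of the second kind. Those that remain form a chain $(R_j)_{j\in\mathbb Z}$ along $\alpha$. For $j<j'$ we have $K(R_j,R_{j'})=q_{j+1}\cdots q_{j'}$, where $q_j\in\{q,q^2\}$, and the product of the $q_j$ over a period is $q^L$. Let $W$ be the shift $(W\varphi)(R_j)=q_j\varphi(R_{j-1})$. A telescoping sum shows that the kernel of the chain is
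\[
(1-W)^{-1}\operatorname{diag}(1-q_j^2)\,(1-W^{\mathsf T})^{-1}.
\]
Its twisted determinant is $\prod(1-q_j^2)$ divided by $(1-zq^L)(1-z^{-1}q^L)$, as required.

If $\alpha$ is a line, then for small $r$ the matrix $K_r$ is the tensor product of $k$ with the kernel of such a chain. The factor that depends on $z$ is then squared.
\end{proof}

\begin{proof}[Proof of Theorem C]
Let $q\neq0$ be small and put $A=(\partial_qM)K$. The entries of $A$ are $O(|q|^{\delta(R,R')})$, so the following sums converge absolutely by Lemma~\ref{lem:geom}(2). By Proposition~\ref{prop:inverse}, the inverse of $M_c$ has entries $\sum_{\eta\in\Gamma}K(R,\eta R')$. Hence
\begin{equation}\label{eq:trace}
\partial_q\log\det M_c=\sum_{R\bmod\Gamma}\ \sum_{\eta\in\Gamma}A(R,\eta R).
\end{equation}

The terms with $\eta=1$ sum to $\sum_{\sigma\bmod\Gamma}\tr\bigl((\partial_qN_\sigma)\,k^{\otimes\codim\sigma}\bigr)$. Regions contribute zero. So do vertices, because $\tr(1-k)=0$. Each of the $2V$ edges contributes $-\partial_q\log(1-q^2)$.

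For $\gamma$ primitive and $j\ge1$, the conjugates of $\gamma^j$ contribute $\sum_{R\bmod\gamma}A(R,\gamma^jR)$. By dominated convergence, this is the limit as $r\to\infty$ of the coefficient of $z^j$ in
\[
\tr\bigl(\partial_qM_r[z]\,K_r[z]\bigr)=\partial_q\log\det M_r[z].
\]
By Lemma~\ref{lem:annulus}, that coefficient is $-m_\gamma\,\partial_q(q^{jL}/j)$. Summing, and integrating from $q=0$, we find
\[
(1-q^2)^{2V}\det M_c=\prod_\gamma\bigl(1-q^{i(c,\gamma)}\bigr)^{m_\gamma}.
\]
The classes with $m_\gamma=2$ are the two orientations of $c$, and for these $i(c,\gamma)=2V$.
\end{proof}

\section{Uniform estimates and continuation}

We return to a fine approximation of $\mu$ and put $q=e^{-sw}$ and $a=\Re s>0$. Then $t=\tanh(sw/2)/w$ tends to $s/2$ locally uniformly. By Theorem C,
\begin{equation}\label{eq:Z}
Z_n(s):=(1-q^2)^{2V}\det M_c=(1-e^{-2swV})^2\,\zeta_{\mu_n}(s)
\end{equation}
is holomorphic for $a>0$. Since $wV\to\infty$, the factor in front of $\zeta_{\mu_n}$ tends to $1$ locally uniformly.

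Using Lemma~\ref{lem:geom}(2), choose $a_0>h(\mu)$ such that the series $\sum_\eta e^{-a_0d(x,\eta y)}$ is dominated by a convergent one, uniformly in $n$. Fix a bounded domain $\Omega\ni a_0$ whose closure lies in $\Re s>0$. In this section $n$ is large and $s\in\Omega$. Constants may depend on $\Omega$ and on the approximating sequence, but not on $n$ or $s$.

\subsection{A uniform Fredholm property}

Let $H$ be the space of $\Gamma$-invariant complex functions on regions, with the Hilbert norm
\[
\|\varphi\|^2:=w^2\sum_{v\bmod\Gamma}|\nabla\varphi(v)|^2 .
\]
We regard $M_c$ as a map from $H$ to its dual, and measure $M_c^{-1}$ in the corresponding operator norm.

For a vertex $u\in\widetilde S$ and $I\subset\{1,2\}$, put $\varphi^{u,I}(R):=D_I\bigl(K(R,-)\bigr)(u)$. Proposition~\ref{prop:inverse} gives
\begin{equation}\label{eq:green}
M(\varphi^{u,I},\psi)=D_I\psi(u)
\end{equation}
for finitely supported $\psi$. Let $m(u,v)\in\{0,1,2\}$ be the number of lines that contain both $u$ and $v$.

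\begin{lemma}\label{lem:kernel}
For all $u$, $I$, $R$, $v$ and every unit ball $B$,
\[
|\varphi^{u,I}(R)|\le Ce^{-ad(u,R)},\qquad|\nabla\varphi^{u,I}(v)|\le Cw^{-m(u,v)}e^{-ad(u,v)},\qquad w^2\sum_{v\in B}w^{-m(u,v)}\le C.
\]
At $s=a_0$ we have $\|M_c^{-1}\|\le C$.
\end{lemma}
\begin{proof}
The kernel $K$ is a product over lines, and so is $D_J\varphi^{u,I}(v)$. A line through neither vertex contributes $q$ if it separates them, and $1$ otherwise. A line through exactly one of them contributes $(1+q)/2$ or $\pm(1-q)/(2w)$. A line through both contributes $(1+q)/2$, or $0$, or $(1-q)/(2w^2)$. Since $|1-q|\le|s|w$, the second bound follows. The first is proved in the same way. The third holds because $B$ contains at most $C/w^2$ vertices, of which at most $C/w$ lie on a given line.

Any functional $F$ on $H$ can be written as $F(\psi)=w^2\sum_{u\bmod\Gamma}\sum_Ib_I(u)D_I\psi(u)$ with $w^2\sum|b_I(u)|^2=\|F\|^2$. Extend $b$ invariantly. At $s=a_0$, equation \eqref{eq:green} gives
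\[
M_c^{-1}F=w^2\sum_{u\in\widetilde S}\sum_Ib_I(u)\,\varphi^{u,I}.
\]
The symmetric kernel $w^{2-m(u,v)}e^{-a_0d(u,v)}$ has uniformly bounded row sums. Schur's test now gives $\|M_c^{-1}F\|\le C\|F\|$.
\end{proof}

\begin{lemma}\label{lem:compact}
We have $\sup|\varphi|\le C\|\varphi\|$ on $H$. For each $\eps>0$ and large $n$, there is a subspace $H'\subset H$, of codimension bounded independently of $n$, on which
\[
\sup|\varphi|\le\eps\|\varphi\|\qquad\text{and}\qquad\Bigl|w^2\sum_{v\bmod\Gamma}\theta_v\bigl(D_1\varphi\,\overline{D_2\varphi}+D_2\varphi\,\overline{D_1\varphi}\bigr)\Bigr|\le\eps\|\varphi\|^2 .
\]
\end{lemma}
\begin{proof}
For an edge $e$, let $J(e)$ be the jump of $\varphi$ from its right side to its left side, divided by $2w$. On the two edges of line $j$ at $v$ we have
\begin{equation}\label{eq:jump}
J=D_j\varphi(v)\pm wD_{12}\varphi(v).
\end{equation}
Fix a ball $B$ of bounded radius that surjects onto $S$. By Lemma~\ref{lem:geom}, there is a concentric ball $B'$ of bounded radius that contains all edges meeting $B$, and in which every line $\lambda$ meeting $B$ has between $1/w$ and $C/w$ vertices. By \eqref{eq:jump}, $|J|$ is bounded along $\lambda\cap B$ by the average of $|\nabla\varphi|$ over these vertices plus $2w\sum|D_{12}\varphi|$. Cauchy--Schwarz gives
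\[
\sup_{\lambda\cap B}|J|^2\le Cw\sum_{v\in\lambda\cap B'}|\nabla\varphi(v)|^2,\qquad\text{and hence}\qquad w\sum_\lambda\sup_{\lambda\cap B}|J|^2\le C\|\varphi\|^2 .
\]
Let $x,y\in B$ lie off the lines. Adding the jumps along a generic segment between their regions, and applying Cauchy--Schwarz again, we obtain
\begin{equation}\label{eq:holder}
|\varphi(x)-\varphi(y)|\le C\,d(x,y)^{1/2}\|\varphi\| .
\end{equation}
Since $w^2V\ge1/C$, some vertex has $|D_\emptyset\varphi|\le C\|\varphi\|$. This proves the first assertion.

Fix $0<\kappa<1$. We bound the size $N$ of a $\kappa$-separated subset of $(B,d)$, lying off the lines, by Dudley's sampling argument \cite{Du}. Any two of its points are separated by a proportion at least $\kappa/C$ of the lines meeting $B$. A random choice of $l\le C\kappa^{-1}(1+\log N)$ such lines therefore separates all pairs with positive probability. These lines cut the plane into at most $l^2+1$ pieces, so $N$ is bounded in terms of $\kappa$. If $\varphi$ vanishes on a maximal $\kappa$-separated set, then \eqref{eq:holder} gives $\sup|\varphi|\le C\kappa^{1/2}\|\varphi\|$.

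For the last inequality, consider the $2V$ passages of $c$ through its double points, in cyclic order. If $p$ is the passage through $v$ along line $j$, put $f(p)=D_j\varphi(v)$, and let $p^*$ be the other passage through $v$. Give each passage mass $w^2$. The sum to be estimated is $\langle\Theta f,f\rangle$, where $(\Theta f)(p)=\theta_vf(p^*)$. We have $\|\Theta\|\le1$ and $\|f\|_{L^2}\le\|\varphi\|$.

Divide the passages into consecutive blocks, each of size between $\kappa/w$ and $3\kappa/w$. Let $\Pi$ be the orthogonal projection that averages over blocks. By \eqref{eq:jump}, the squared oscillation of $f$ on a block is at most $C\kappa w\sum|D_{12}\varphi|^2$, summed over that block. Thus $\|f-\Pi f\|_{L^2}\le C\kappa\|\varphi\|$.

Each block lies on an arc of $c$ of length at most $C$. Two such arcs cross at most $C$ times, because two lines cross at most once and only boundedly many lifts of one arc come near a given lift of the other. In the basis of normalized indicator functions of blocks, the entries of $\Pi\Theta\Pi$ are therefore at most $Cw^2/(\kappa w)$ in absolute value. There are at most $C/(\kappa w)$ blocks. So the squared Hilbert--Schmidt norm of $\Pi\Theta\Pi$ is at most $C\kappa^{-4}$, and at most $C\kappa^{-6}$ of its singular values exceed $\kappa$. If $f$ is orthogonal to the corresponding singular vectors, then $|\langle\Theta f,f\rangle|\le C\kappa\|\varphi\|^2$.

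We impose both sets of linear conditions and take $\kappa$ small.
\end{proof}

\begin{proposition}\label{prop:fredholm}
There are holomorphic functions $\Delta_n$ on $\Omega$ with
\[
|\Delta_n|\le C,\qquad|\Delta_n(a_0)|\ge1/C,\qquad\|M_c^{-1}\|\le C/|\Delta_n|\quad\text{wherever }\Delta_n\neq0 .
\]
\end{proposition}
\begin{proof}
By \eqref{eq:form} and Lemma~\ref{lem:compact}, we have $\|M_c\|\le C$. Write
\[
M_c(\varphi,\bar\varphi)=w^2\sum_{v\bmod\Gamma}\bigl(|D_\emptyset\varphi|^2+|D_1\varphi|^2+|D_2\varphi|^2+t^{-2}|D_{12}\varphi|^2\bigr)+E(\varphi).
\]
By \eqref{eq:leibniz}, the remainder $E(\varphi)$ consists of the sum estimated in Lemma~\ref{lem:compact} and of terms bounded by $C\sup|\varphi|\cdot\|\varphi\|$. Hence $|E(\varphi)|\le C\eps\|\varphi\|^2$ on $H'$. Both $\Re t$ and $\Re t^{-1}$ are at least $1/C$ on $\Omega$. For small $\eps$ it follows that
\[
\Re\bigl(t\,M_c(\varphi,\bar\varphi)\bigr)\ge\|\varphi\|^2/C\qquad(\varphi\in H').
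\]

Represent the sesquilinear form $M_c(\varphi,\bar\psi)$ by an operator on $H$. Its compression to $H'$ has a uniformly bounded inverse. The Schur complement on $(H')^\perp$ is then a bounded holomorphic matrix of bounded size. Let $\Delta_n$ be its determinant. The block inversion formula and Cramer's rule give the first and third bounds. The inverse of the Schur complement is a compression of the full inverse, so the second bound follows from Lemma~\ref{lem:kernel}.
\end{proof}

\subsection{Bounding the logarithmic derivative}

A bound on $\|M_c^{-1}\|$ does not directly bound a trace, since $\dim H\to\infty$. To pass from one to the other, we split off the part of $\varphi^{u,I}$ near the two lines through $u$. This part contains all the large differences. Its sum over $\Gamma$ converges for every $a>0$, because a neighborhood of two lines grows only linearly.

\begin{lemma}\label{lem:cutoff}
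For each $r$ there are $r'$ and $C$ with the following property. For every set $X\subset\widetilde S$ there is a $[0,1]$-valued function $\beta$ on regions with $|\nabla\beta|\le C$, which equals $1$ within distance $r$ of $X$ and vanishes beyond distance $r'$.
\end{lemma}
\begin{proof}
Choose $o$ off the lines. Let $p\colon[0,\infty)\to[0,1]$ be a fixed smooth function of compact support, such that $f:=p(d(-,o))$ equals $1$ on all regions within distance $\operatorname{diam}S$ of $o$. On $\st v$ the function $d(-,o)$ has the form $\mathrm{const}+\frac w2(\pm\epsilon_1\pm\epsilon_2)$. Hence $|\nabla f|\le C$. Put $\beta=1-\prod_\eta(1-f\circ\eta^{-1})$, where $\eta$ ranges over the elements of $\Gamma$ with $\rho(\eta o,X)\le r+\operatorname{diam}S$. By Lemma~\ref{lem:geom}(2), the support of $f$ is uniformly bounded. So only boundedly many factors differ from $1$ at each vertex, and the claims follow.
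\end{proof}

\begin{proposition}\label{prop:logder}
Wherever $M_c$ is invertible in $\Omega$, we have $|Z_n'/Z_n|\le C\bigl(1+\|M_c^{-1}\|\bigr)$.
\end{proposition}
\begin{proof}
The factor $(1-q^2)^{2V}$ in \eqref{eq:Z} removes the terms with $\eta=1$ from \eqref{eq:trace}. Only two coefficients in \eqref{eq:form} depend on $s$. For large $a$ we therefore have
\begin{equation}\label{eq:logder}
\frac{Z_n'}{Z_n}=w^2\sum_{u\bmod\Gamma}\Bigl((t^2)'\,G_{u,\emptyset}+(t^{-2})'\,G_{u,12}\Bigr),\qquad G_{u,I}:=\sum_{\eta\neq1}D_I\varphi^{u,I}(\eta u).
\end{equation}
The derivatives $(t^{\pm2})'$ are bounded on $\Omega$, and $w^2V\le C$. It suffices to continue $G_{u,I}$ and to bound it on average over $u$.

Fix $u$ and $I$. Write $\varphi=\varphi^{u,I}$, and let $X$ be the union of the two lines through $u$. By Lemma~\ref{lem:geom}(2), a neighborhood of $X$ of bounded radius can be covered by unit balls with centers $x_j$ such that
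\begin{equation}\label{eq:linear}
\sum_je^{-ad(u,x_j)}\le C .
\end{equation}
Take $\beta$ from Lemma~\ref{lem:cutoff} with $r=1$, and put $\varphi_1=\beta\varphi$ and $\varphi_2=(1-\beta)\varphi$. For $\psi\in H$ define
\[
\|\psi\|_1:=\sup|\psi|+w^2\sum_{v\bmod\Gamma}|\nabla\psi(v)| .
\]
By Lemma~\ref{lem:compact}, $\|\psi\|_1\le C\|\psi\|$. By Lemma~\ref{lem:kernel} and \eqref{eq:linear}, the sum $\Phi_1:=\sum_\eta\varphi_1\circ\eta$ is holomorphic for $a>0$, and $\|\Phi_1\|_1\le C$.

The function $\varphi_2$ vanishes around every vertex of $X$. Lemma~\ref{lem:kernel} thus gives $|\nabla\varphi_2(v)|\le Ce^{-ad(u,v)}$ at \emph{all} vertices. By \eqref{eq:green}, the function $M\varphi_2=M\varphi-M\varphi_1$ is supported within bounded distance of $X$. Let $\tilde\beta$ be a second cutoff from Lemma~\ref{lem:cutoff} that equals $1$ within this distance. For $\psi\in H$ put
\[
F(\psi):=\sum_R(M\varphi_2)(R)\,\psi(R)=M(\varphi_2,\tilde\beta\psi).
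\]
By \eqref{eq:form} and \eqref{eq:linear}, the functional $F$ is holomorphic for $a>0$ and satisfies $|F(\psi)|\le C\|\psi\|_1$.

For large $a$ the sum $\Phi_2:=\sum_\eta\varphi_2\circ\eta$ also converges. In that range $\Phi_2=M_c^{-1}F$, and $M_c(\Phi_1+\Phi_2,\psi)=D_I\psi(u)$ for all $\psi\in H$. Taking $\psi=\Phi_2$ and using the symmetry of $M_c$, we get $D_I\Phi_2(u)=F(\Phi_1+\Phi_2)$. Since $D_I\varphi_2(u)=0$, this yields
\begin{equation}\label{eq:G}
G_{u,I}=\sum_{\eta\neq1}D_I\varphi_1(\eta u)+F(\Phi_1)+F(M_c^{-1}F).
\end{equation}
The right-hand side is meromorphic for $a>0$, so \eqref{eq:logder} holds there with this meaning of $G_{u,I}$. The last two terms of \eqref{eq:G} are bounded by $C(1+\|M_c^{-1}\|)$. By Lemma~\ref{lem:kernel} and \eqref{eq:linear}, the first term is bounded by
\[
C+\frac Cw\sum_{\eta\neq1,\ \eta u\in X}e^{-ad(u,\eta u)} .
\]
All lines are translates of a single line $\lambda$. It therefore remains to prove that
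\begin{equation}\label{eq:loops}
\sum_u\ \sum_{\eta\neq1,\ \eta u\in\lambda}e^{-ad(u,\eta u)}\le\frac Cw ,
\end{equation}
where $u$ ranges over the $2V$ vertices in one period of $\lambda$.

The elements $\eta$ that preserve $\lambda$ contribute at most $4V\sum_{j\ge1}e^{-aw(2Vj-1)}$. This tends to zero, since $V$ is comparable to $w^{-2}$. For any other $\eta$, the vertex $u$ is determined by $\eta$, as the only point of $\lambda\cap\eta^{-1}\lambda$. Divide $\lambda$ into consecutive unit segments $\lambda_j$. For given $j$ and $j'$, at most $C$ elements $\eta$ satisfy $\eta\lambda_j\cap\lambda_{j'}\neq\emptyset$. Each contributes at most $Ce^{-|j-j'|/C}$. One period of $\lambda$ meets at most $C/w$ of the segments $\lambda_j$. Summing over $j$ and $j'$ proves \eqref{eq:loops}.
\end{proof}

\subsection{Passing to the limit}\label{sec:limit}

\begin{proof}[Proof of Theorem A]
Consider any subsequence of a fine approximation of $\mu$. By Proposition~\ref{prop:fredholm} and Montel's theorem, it has a further subsequence along which $\Delta_n\to\Delta$ locally uniformly on $\Omega$, with $\Delta(a_0)\neq0$. The zeros of $\Delta$ are isolated, so their complement $\Omega'$ is connected. By Proposition~\ref{prop:logder}, the functions $Z_n'/Z_n$ are eventually bounded on each compact subset of $\Omega'$. The values $Z_n(a_0)$ converge. Integrating along paths from $a_0$ shows that the $Z_n$ are locally bounded on $\Omega'$. By the maximum principle they are locally bounded on $\Omega$.

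Thus the full sequence $(Z_n)$ is a normal family on $\Omega$. By \eqref{eq:ratio} and \eqref{eq:Z}, every limit agrees with $\zeta_\mu$ near $a_0$. Since $\Omega$ is arbitrary, the functions $Z_n$, and hence the $\zeta_{\mu_n}$, converge locally uniformly on $\Re s>0$ to a holomorphic extension of $\zeta_\mu$.

Now let $\mu_j\to\mu$ be any sequence of filling currents, and fix a compact subset of the half-plane. By what we have proved, we can choose a weighted primitive geodesic $w_jc_j$ within distance $1/j$ of $\mu_j$, with $w_j<1/j$ and with $|\zeta_{w_jc_j}-\zeta_{\mu_j}|<1/j$ on that subset. The currents $w_jc_j$ form a fine approximation of $\mu$. Hence $\zeta_{\mu_j}\to\zeta_\mu$ uniformly on the subset.
\end{proof}

For Corollary B we need that $\ell_g$ is the length function of a current. General duality results of this kind have been announced by Mart\'inez-Granado and Thurston. We deduce the case we need from the following theorem of de Graaf and Schrijver \cite{dGS}. The edges of an Eulerian graph $G$ embedded in $S$ can be decomposed into closed curves $C_1,\dots,C_r$ with the following property: for each free homotopy class $\gamma$, the least number of crossings of $G$ with a representative that avoids the vertices equals $\sum_li(C_l,\gamma)$.

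\begin{proof}[Proof of Corollary B]
List the conjugacy classes of $\Gamma$, starting with a filling one. Choose a shortest closed $g$-geodesic in each of the first $j$ classes. Their union is a finite connected graph whose faces are disks. Choose $\eps>0$ and positive even integers $m_e$ such that $\eps m_e$ lies between the length of the edge $e$ and $1+1/j$ times that length.

In the dual graph, replace the edge dual to $e$ by $m_e$ parallel copies. The result is Eulerian. Its least number of crossings with $\gamma$ is the least total weight $\sum m_e$ of a closed edge path in the class $\gamma$. The theorem above thus gives a current $\mu_j=\eps\sum_lC_l$, where contractible curves are discarded. It satisfies $\ell_{\mu_j}\ge\ell_g$ on all classes, and $\ell_{\mu_j}\le(1+1/j)\ell_g$ on the first $j$ classes.

Since the first class is filling, a subsequence of the $\mu_j$ converges to a current $\mu$, and $\ell_\mu=\ell_g$. This current is filling because $\ell_g\ge\ell_0/C$. So Theorem A applies.

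If $g_j\to g$ in the $C^0$ topology, then $\ell_{g_j}\to\ell_g$. The associated currents lie in a compact set, and each of their limit points has length function $\ell_g$. The second part of Theorem A gives the asserted continuity.
\end{proof}

The same estimates apply to orbit counting. For $x,y\in\mathbb H^2$, let $d_\mu(x,y)$ be the $\mu$-measure of the set of geodesics that separate $x$ from $y$. Call $x$ \emph{generic} if the set of geodesics through $x$ is $\mu$-null. Almost every point is generic, by Fubini's theorem.

\begin{proposition}
If $\mu$ is filling and $x,y$ are generic, then the Poincar\'e series $\sum_{\eta\in\Gamma}e^{-sd_\mu(x,\eta y)}$ extends meromorphically to $\Re s>0$.
\end{proposition}
\begin{proof}
Choose points $x_n\to x$ and $y_n\to y$ off the lines of the $n$-th arrangement. Let $P_n(s)$ be the entry of $M_c^{-1}$ at their regions. For $a\ge a_0$ it equals $\sum_\eta e^{-sd(x_n,\eta y_n)}$. Genericity and weak-$*$ convergence give $d(x_n,\eta y_n)\to d_\mu(x,\eta y)$ for each $\eta$. So $P_n$ converges to the Poincar\'e series in this range. By Lemma~\ref{lem:compact} and Proposition~\ref{prop:fredholm}, the functions $\Delta_nP_n$ are holomorphic and uniformly bounded on $\Omega$. Along a subsequence, both $\Delta_nP_n$ and $\Delta_n$ converge. The quotient of their limits continues the series to $\Omega$.
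\end{proof}

\subsection{Computations}

Applying \eqref{eq:form} to the constant function gives
\begin{equation}\label{eq:one}
M_c(1,1)=\chi(S)+V\tau^2 .
\end{equation}

\begin{example}
Suppose that $S\setminus c$ is a single disk. Then $\chi(S)=1-V$, and $M_c$ is the scalar \eqref{eq:one}. Theorem C becomes
\[
\prod_\gamma\bigl(1-q^{i(c,\gamma)}\bigr)=\frac{(1-q^2)^{2V}}{(1-q^{2V})^2}\cdot\frac{1-(4V-2)q+q^2}{(1+q)^2}.
\]
The reciprocal of the last factor is the growth series of the dual tiling, in which $4V$ squares meet at each vertex; compare \cite{CW}.
\end{example}

Equation \eqref{eq:one} also yields a version for currents of Katok's entropy inequality \cite{Ka}.

\begin{proposition}
Every filling current satisfies $h(\mu)^2\,i(\mu,\mu)\ge8|\chi(S)|$.
\end{proposition}
\begin{proof}
For real $s>h(\mu_n)$ the Euler product converges, so the real symmetric matrix $M_c$ is invertible by \eqref{eq:Z}. It tends to the identity as $s\to\infty$, and is therefore positive definite in this range. By \eqref{eq:one},
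\[
|\chi(S)|<V\tanh^2(sw/2)\le\frac{s^2w^2V}4=\frac{s^2\,i(\mu_n,\mu_n)}8 .
\]
Let $s$ decrease to $h(\mu_n)$, and then let $n\to\infty$.
\end{proof}

For comparison, the Liouville current of a hyperbolic metric has $h^2\,i(\mu,\mu)=\pi^2|\chi(S)|$. We do not claim that the constant $8$ is optimal.

\begin{remark}[The imaginary axis]
The argument uses $\Re s>0$ for the coercivity in Proposition~\ref{prop:fredholm} and for the summability along lines in \eqref{eq:linear}. Both fail on the imaginary axis, and we do not determine which currents admit a continuation across it. Our constants also depend on $\Omega$. In particular, Theorem A gives no zero-free strip to the left of $\Re s=h(\mu)$, and by itself implies no exponential error term for counting closed curves.
\end{remark}

\end{document}
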